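\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,esint}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\ddb}{\sqrt{-1}\partial\overline\partial}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}

\title[Curvature decay and volume growth]{Curvature decay and volume growth of K\"ahler manifolds with positive Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We show that a complete noncompact K\"ahler manifold whose Ricci curvature is nonnegative, and positive at one point, has maximal volume growth if its scalar curvature decays quadratically on average. By a recent estimate of Jiang and Liu, the two conditions are then equivalent. This equivalence was conjectured by Ni and proved by Liu under nonnegative bisectional curvature. We deduce it from a lower bound for the average scalar curvature which has the optimal order and holds for every rate of volume growth.
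\end{abstract}
\maketitle

\section{\bf{Introduction}}

In \cite{N}, Ni conjectured that three conditions are equivalent on a complete noncompact K\"ahler manifold whose bisectional curvature is nonnegative and positive at one point. They are maximal volume growth, average quadratic decay of the scalar curvature, and the existence of a nonconstant holomorphic function of polynomial growth. Liu proved the conjecture in \cite{L1}, \cite{L2}.

It is natural to ask whether the first two conditions remain equivalent when only the Ricci curvature has a sign. Jiang and Liu \cite{JL} recently proved that maximal volume growth implies the decay in this generality. In this paper we prove the other implication, which to our knowledge was open.

\begin{definition}
Let $(M^n,p)$ be a complete noncompact K\"ahler manifold with $Ric\geq 0$ and scalar curvature $S$. Put $r=d(p,\cdot)$ and
\[
V(t)=\vol B(p,t),\qquad v=\lim_{t\to\infty}\frac{V(t)}{t^{2n}},\qquad k(t)=\fint_{B(p,t)}S,
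\]
\[
\gamma=\liminf_{R\to\infty}\frac{1}{\log R}\int_1^R tk(t)\,dt .
\]
We say that $M$ has maximal volume growth if $v>0$.
\end{definition}

Our main theorem is the following.

\begin{theorem}\label{thm1}
Let $(M^n,p)$ be a complete noncompact K\"ahler manifold. Suppose that the Ricci curvature is nonnegative, and positive at some point.

(I) $M$ has maximal volume growth if and only if $t^2k(t)$ is bounded. Both conditions are equivalent to $\gamma<\infty$.

(II) If $t^{\alpha}k(t)$ is bounded for some $0<\alpha\leq 2$, then $\inf_{t\geq1}t^{-\alpha n}V(t)>0$.

(III) If $n\geq 2$ and $r^2S$ is bounded, then $M$ has maximal volume growth.
\end{theorem}

Part III is not a formal consequence of part I, because pointwise decay does not give average decay when the volume grows slowly. All three parts come from one inequality.

\begin{theorem}\label{thm2}
Let $(M^n,p)$ be a complete noncompact K\"ahler manifold with $Ric\geq0$. Let $L$ be a Hermitian holomorphic line bundle with curvature form $\sigma\geq 0$, and set $k_\sigma(t)=\fint_{B(p,t)}\tr\sigma$. For each $0<a<\int_M\sigma^n$ there is a constant $D$ such that for all $R\geq1$,
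\begin{equation}\label{main1}
\int_1^R tk_\sigma(t)\,dt\geq c(n)\,a^{\frac1n}\int_1^R tV(t)^{-\frac1n}\,dt-D,
\end{equation}
\begin{equation}\label{main2}
\int_1^R V(t)^{\frac1n}k_\sigma(t)\,\frac{dt}{t}\geq c(n)\,a^{\frac1n}\log R-D.
\end{equation}
\end{theorem}

One may read (\ref{main2}) as a noncompact version, averaged over the radius, of the Khovanskii-Teissier inequality $(\int\sigma^n)^{1/n}(\int\omega^n)^{1-1/n}\leq\int\sigma\wedge\omega^{n-1}$. We record three consequences.

\begin{cor}\label{cor1}
Let $M^n$ be a complete noncompact K\"ahler manifold with $Ric\geq0$. If $\gamma<\infty$, then
\begin{equation}\label{bez1}
\int_M Ric^n\leq C(n)\,v\,\gamma^n.
\end{equation}
In particular, $\int_MRic^n<\infty$ whenever $M$ has maximal volume growth. If $n\geq2$, then in all cases
\begin{equation}\label{bez2}
\int_M Ric^n\leq C(n)\liminf_{R\to\infty}\frac1{\log R}\int_{B(p,R)}S^n .
\end{equation}
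\end{cor}

\begin{cor}\label{cor2}
A complete noncompact K\"ahler manifold of dimension $n\geq2$ with $Ric>0$ and $r^2|Rm|$ bounded is quasiprojective.
\end{cor}

\begin{cor}\label{cor3}
Let $M^n$ be a complete noncompact K\"ahler manifold with $Ric\geq0$. Let $F:M\to\mathbb C^n$ be a holomorphic map whose Jacobian is not identically zero. Then there is a constant $D$ such that for all $R\geq1$,
\[
\log\sup_{B(p,2R)}|F|\geq c(n)\int_1^RtV(t)^{-\frac1n}\,dt-D .
\]
In particular, if $|F|=O(r^d)$, then $v\geq c(n)d^{-n}$.
\end{cor}

\begin{remark}
Positivity at one point cannot be dropped from theorem \ref{thm1}, as the flat manifold $\mathbb C^{n-1}\times\mathbb C^*$ shows. Part III fails for $n=1$, on the cigar. The exponent in part II is optimal for $\frac2{n+1}\leq\alpha\leq2$; see section 5.
\end{remark}

\begin{remark}
The third condition of Ni does not carry over as it stands. For $n\geq2$, give $\mathbb{CP}^{n-1}\times\mathbb C$ the product of the Fubini-Study metric and a positively curved asymptotically conical metric. Then $Ric>0$ and the coordinate on $\mathbb C$ has polynomial growth, but $v=0$. Corollary \ref{cor3} gives one direction of the natural substitute. We do not prove its converse. Nor do we know whether the average over the radius in (\ref{main2}) can be removed.
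\end{remark}

Let us compare these statements with earlier work. The closest result is due to Liu.

\begin{theorem}\cite{L1}
A complete noncompact K\"ahler manifold with nonnegative bisectional curvature, Ricci curvature positive at one point and average quadratic decay of the scalar curvature has maximal volume growth.
\end{theorem}

His proof solves the equation $\ddb u=Ric$ and then applies the three circle theorem. Both steps need more than a Ricci bound. For positive bisectional curvature, Chen and Zhu \cite{CZ} proved that $V(t)$ grows at least like $t^n$ and that $k(t)$ decays at least linearly. Part II shows that, under the Ricci hypothesis alone, the second property implies the first.

Mok \cite{M} proved quasiprojectivity assuming $Ric>0$, quadratic curvature decay, maximal volume growth and $\int_MRic^n<\infty$. Liu removed the last hypothesis.

\begin{theorem}\label{thmL}\cite{L3}
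A complete noncompact K\"ahler manifold of dimension $n\geq2$ with $Ric>0$, maximal volume growth and $r^2|Rm|$ bounded is quasiprojective.
\end{theorem}

By part III, the volume hypothesis is redundant as well. This is corollary \ref{cor2}.

Under maximal volume growth, the finiteness of $\int_MRic^n$ was known when the bisectional curvature is nonnegative or the full curvature tensor decays quadratically; see \cite{L4} and proposition 2.1 of \cite{LN}. For positive sectional curvature it is proved in \cite{DPS} with no volume assumption. Liu and Ni \cite{LN} showed that a closed semipositive $(1,1)$-form in $L^n$ has zero top power, provided the quadratic orthogonal bisectional curvature is also nonnegative. For the Ricci form, (\ref{bez2}) removes this extra hypothesis.

H. Wang \cite{W} recently bounded the dimension of the space of holomorphic functions of degree at most $d$ by $C(n)(1+d)^n$, assuming only $Ric\geq0$. For our purposes the count of sections must also depend on the volume.

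\medskip

The main idea comes from the proof of theorem \ref{thmL}, which builds on \cite{M}. There the norm of a pluri-anticanonical section is twisted by a solution of a Poisson equation, so that its logarithm becomes subharmonic. The sections are then counted with constants independent of the power $q$ of the bundle. In \cite{L3} maximal volume growth is assumed, and the count limits the number of sections. We use the count in the opposite direction: positivity produces many sections, and they force the volume to be large. This requires three changes.

\medskip

1. The count in \cite{L3} rests on a multiplicity estimate, proved by comparison with a noncollapsed tangent cone. We use instead the mean value inequality on balls of radius about $q^{-1/2}$, as in the work of Berndtsson \cite{Bn} and Berman \cite{Bm} on holomorphic Morse inequalities.

\medskip

2. We fix the radius $R$ and let $q\to\infty$ first. The small balls are then almost Euclidean, however collapsed $M$ is at scale $R$.

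\medskip

3. A count at a single radius loses a factor $\log R$, which is too much for part I. We therefore vary a Gaussian weight and integrate the derivative of a Gram determinant. Such determinants were used by P. Li \cite{Li} for harmonic sections and by Berman and Boucksom \cite{BB} for Bergman measures.

\medskip

Section 2 contains three preliminary estimates. We prove theorem \ref{thm2} in section 3, and theorem \ref{thm1} and the corollaries in section 4. Section 5 gives examples. The preprint \cite{JL} is used only to pass from $v>0$ to the boundedness of $t^2k(t)$.

Our conventions are as follows. Manifolds are connected and $\Delta$ is the Laplace-Beltrami operator. The trace is normalized by $\tr(\ddb f)=\Delta f$, so that $\tr Ric=S$. If $e$ is a local holomorphic frame of $L$, then $\sigma=-\ddb\log|e|^2$. Differential inequalities for Lipschitz functions hold in the sense of distributions. The letters $C,c$ denote positive constants depending only on $n$. The letter $D$ denotes constants which may depend on the fixed data, but never on $R$ or $q$. All of them may change from line to line.

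\section{\bf{Preliminary results}}

In sections 2 and 3, $M$ and $L$ are as in theorem \ref{thm2}. We use the Bishop-Gromov theorem freely, together with the Laplacian comparison $\Delta d(z,\cdot)\leq (2n-1)/d(z,\cdot)$. In particular $\Delta r^2\leq4n$.

We begin with a pointwise bound. Only the trace of the curvature enters.

\begin{prop}\label{p1}
There is $C_1=C_1(n)$, and for each $R\geq1$ there is $\tau_0=\tau_0(M,p,R)\in(0,1]$, with the following property. Let $\mu>0$ and let $\phi$ be a Lipschitz function on $B(p,2R)$ with $\Delta\phi\geq\tr\sigma-4n\mu$. If $4nq\mu\geq\tau_0^{-2}$, then every holomorphic section $s$ of $L^q$ satisfies
\begin{equation}\label{mv}
\sup_{B(p,R)}|s|^2e^{q\phi}\leq C_1(q\mu)^n\int_{B(p,2R)}|s|^2e^{q\phi}.
\end{equation}
\end{prop}

\begin{proof}
Assume $s\not\equiv0$. Put $A=|s|^2$ and $f=Ae^{q\phi}$. Since $A$ is smooth and nonnegative and $\phi$ is Lipschitz,
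\[
\Delta f\geq e^{q\phi}\Big(\Delta A+2q\langle\nabla A,\nabla\phi\rangle+q^2A|\nabla\phi|^2+qA(\tr\sigma-4n\mu)\Big).
\]
The right side is a locally bounded function. Off the zero set of $s$, which has measure zero, we have $\Delta A=|\nabla A|^2/A-qA\tr\sigma$. So the bracket equals $|\nabla A+qA\nabla\phi|^2/A-4nq\mu A$ almost everywhere. Hence
\[
\Delta f\geq-\tau^{-2}f,\qquad \tau=(4nq\mu)^{-\frac12}\leq\tau_0 .
\]
Thus $f(x)e^{y/\tau}$ is a nonnegative subharmonic function of $(x,y)\in B(p,2R)\times\mathbb R$.

Under $Ric\geq0$, the value of such a function at the center of a ball is at most a dimensional constant times its average over the ball (Li-Schoen \cite{LS}). Apply this to the ball of radius $\tau$ about $(x,0)$, where $x\in B(p,R)$. We get
\[
f(x)\leq\frac{C}{\vol B(x,\tau/2)}\int_{B(x,\tau)}f .
\]
By compactness, we can choose $\tau_0$ so that $\vol B(x,\tau/2)\geq c\tau^{2n}$ for all $x\in B(p,R)$ and $\tau\leq\tau_0$. This gives (\ref{mv}).
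\end{proof}

Next we construct many sections concentrated on a fixed ball. This is the usual peak section argument; we include it because the constants matter.

We need the $L^2$ estimate in the following form (\cite{D}, theorem VIII.6.1). Let $E$ be a Hermitian line bundle with curvature $\Theta\geq0$ on a complete K\"ahler manifold. Let $\eta$ be a smooth, compactly supported, $\overline\partial$-closed $E$-valued $(n,1)$-form, and suppose $\Theta\geq\epsilon\omega$ on its support. Then $\eta=\overline\partial w$ with $\|w\|^2\leq\epsilon^{-1}\|\eta\|^2$.

\begin{prop}\label{p2}
Let $0<a<\int_M\sigma^n$. There is $r_0\geq1$ such that for all large $q$ we can find a finite dimensional space $\mathcal H_q$ of holomorphic sections of $L^q$ with
\begin{equation}\label{sec}
\dim\mathcal H_q\geq c_0\,a\,q^n,\qquad \int_M|s|^2\leq2\int_{B(p,r_0)}|s|^2<\infty\quad\text{for all }s\in\mathcal H_q .
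\end{equation}
Here $c_0>0$ depends only on $n$.
\end{prop}

\begin{proof}
On the open set $\Omega=\{\sigma>0\}$ the form $\sigma$ is a K\"ahler metric. Write $B_\sigma$ for its balls. Since $\sigma^n=0$ outside $\Omega$, there is a compact set $Z\subset\Omega$ with $\int_Z\sigma^n>a$.

For $x\in Z$, choose holomorphic coordinates $z$ centered at $x$ and a holomorphic frame $e$ of $L$ such that $|e|^2=e^{-\varphi}$ with $\varphi=|z|^2+O(|z|^3)$. If $\delta=\delta_x$ is small, then $U=\{|z|<\delta\}$ is relatively compact in the chart and in $\Omega$, and
\[
\tfrac12|z|^2\leq\varphi\leq2|z|^2\ \text{ on }U,\qquad U\subset B_\sigma(x,2\delta),\qquad\int_{B_\sigma(x,6\delta)}\sigma^n\leq C\delta^{2n}.
\]
By compactness and the Vitali lemma, there are finitely many points $x_j$ such that the balls $B_\sigma(x_j,2\delta_j)$ are disjoint and the balls $B_\sigma(x_j,6\delta_j)$ cover $Z$. So the sets $U_j$ are disjoint and
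\begin{equation}\label{vit}
\sum_j\delta_j^{2n}\geq c\,a .
\end{equation}
Choose $r_0\geq 1$ so that $B(p,r_0)$ contains every $U_j$.

Fix $j$ and drop it from the notation. Let $\chi\in C_c^\infty(U)$ satisfy $0\leq\chi\leq1$ and $\chi=1$ on $\{|z|\leq\frac34\delta\}$. Let $P$ be a polynomial in $z$ of degree at most $d=\lfloor q\delta^2/64\rfloor$. Apply the maximum principle to $\zeta^{-d}P(\zeta z)$ on $|\zeta|\geq1$, and then the mean value inequality. This gives
\[
\max_{|z|\leq\delta}|P|^2\leq64^d\max_{|z|\leq\delta/8}|P|^2\leq De^{5q\delta^2/64}\int_{|z|<\delta/4}|P|^2 .
\]
We have $\varphi\geq\frac9{32}\delta^2$ on the support of $\overline\partial\chi$, and $\varphi\leq\frac4{32}\delta^2$ on $\{|z|<\delta/4\}$. Therefore
\begin{equation}\label{err}
\int_M|\overline\partial(\chi Pe^q)|^2\leq De^{-5q\delta^2/64}\int_M|\chi Pe^q|^2 .
\end{equation}

Let $\widetilde{\mathcal H}_q$ be the space of all sums $\tilde s=\sum_j\chi_jP_je_j^q$ with $\deg P_j\leq d_j$. By (\ref{vit}),
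\[
\dim\widetilde{\mathcal H}_q=\sum_j\binom{d_j+n}{n}\geq\frac1{n!}\sum_j\Big(\frac{q\delta_j^2}{64}\Big)^n\geq c_0\,a\,q^n .
\]
Regard $\overline\partial\tilde s$ as an $(n,1)$-form with values in $L^q\otimes K_M^{-1}$. This bundle has curvature $q\sigma+Ric\geq0$. On $\bigcup U_j$ the curvature is at least $\epsilon\omega$, with $\epsilon>0$ independent of $q$.

Let $s$ be the orthogonal projection of $\tilde s$ to the space of $L^2$ holomorphic sections. The $L^2$ estimate and (\ref{err}) show that for large $q$ we have $\|s-\tilde s\|\leq\frac14\|\tilde s\|$ for all $\tilde s\in\widetilde{\mathcal H}_q$. So the projection is injective on $\widetilde{\mathcal H}_q$. Let $\mathcal H_q$ be its image. Since $\tilde s$ is supported in $B(p,r_0)$,
\[
\|s\|_{L^2(B(p,r_0))}\geq\tfrac34\|\tilde s\|\geq\tfrac34\|s\|_{L^2(M)} .
\]
This proves (\ref{sec}).
\end{proof}

The last ingredient is a local variant of the solution of the Poisson equation by Ni, Shi and Tam \cite{NST}. It needs no decay assumption.

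\begin{prop}\label{p3}
Given $r_0\geq1$, there is $D$ such that for every $R\geq r_0$ there is a Lipschitz function $u\leq0$ on $B(p,2R)$ with $\Delta u\geq\tr\sigma$ and
\begin{equation}\label{pot}
-\inf_{B(p,r_0)}u\leq C\int_1^{12R}tk_\sigma(t)\,dt+D .
\end{equation}
\end{prop}

\begin{proof}
Choose $f\in C_c^\infty(B(p,4R))$ with $0\leq f\leq\tr\sigma$ and $f=\tr\sigma$ on $B(p,2R)$. Let $P_t$ be the heat semigroup and $H$ its kernel. Write $V_x(t)=\vol B(x,t)$. The Li-Yau estimate \cite{LY} says
\begin{equation}\label{ly}
H(x,y,t)\leq\frac{C}{V_x(\sqrt t)}\exp\Big(-\frac{d(x,y)^2}{5t}\Big).
\end{equation}
Put $u_1=-\int_0^{R^2}P_tf\,dt\leq0$. This function is smooth and $\Delta u_1=f-P_{R^2}f$. By (\ref{ly}) and volume comparison, $P_{R^2}f\leq Ck_\sigma(4R)$ on $B(p,2R)$.

To correct this error, take a point $z$ with $d(z,p)=4R$ and set
\[
h=R^2\Big(\Big(\frac{2R}{d(z,\cdot)}\Big)^{2n}-1\Big).
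\]
On $B(p,2R)$ we have $2R\leq d(z,\cdot)\leq6R$. So $-R^2\leq h\leq0$ there, and $\Delta h\geq c$ by Laplacian comparison. For a suitable $C$, the function $u=u_1+Ck_\sigma(4R)h$ satisfies $u\leq0$ and $\Delta u\geq\tr\sigma$ on $B(p,2R)$.

It remains to prove (\ref{pot}). Since $k_\sigma(t)\geq2^{-2n}k_\sigma(4R)$ for $4R\leq t\leq8R$,
\[
-k_\sigma(4R)h\leq R^2k_\sigma(4R)\leq C\int_{4R}^{8R}tk_\sigma(t)\,dt .
\]
Now let $x\in B(p,r_0)$ and $y\in B(p,4R)$, and put $\ell=d(x,y)\leq5R$. For $t\leq \ell^2$, (\ref{ly}) and volume comparison give $H(x,y,t)\leq C/V_x(\ell)$. Moreover $\ell^2/V_x(\ell)\leq C\int_\ell^{6\ell/5}t\,dt/V_x(t)$. For $t\geq\ell^2$ we use $H(x,y,t)\leq C/V_x(\sqrt t)$. Together these give
\[
\int_0^{R^2}H(x,y,t)\,dt\leq C\int_{\ell}^{6R}\frac{t\,dt}{V_x(t)} .
\]
By Fubini's theorem,
\[
-u_1(x)\leq C\int_0^{6R}t\Big(\fint_{B(x,t)}\tr\sigma\Big)dt .
\]
The range $t\leq r_0$ contributes at most $D$. For $t\geq r_0$ we have $B(x,t)\subset B(p,2t)\subset B(x,3t)$, so the inner average is at most $3^{2n}k_\sigma(2t)$. This proves (\ref{pot}).
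\end{proof}

\section{\bf{Proof of theorem \ref{thm2}}}

The heart of the proof is the following lower bound for the depth of any potential.

\begin{prop}\label{p4}
Let $0<a<\int_M\sigma^n$ and let $r_0$ be as in proposition \ref{p2}. Let $R\geq r_0$, and let $u\leq0$ be a Lipschitz function on $B(p,2R)$ with $\Delta u\geq\tr\sigma$. Then
\begin{equation}\label{key}
-\inf_{B(p,r_0)}u\geq c\,a^{\frac1n}\int_1^RtV(t)^{-\frac1n}\,dt-D,
\end{equation}
where $D$ is independent of $R$ and $u$.
\end{prop}

\begin{proof}
Fix $R$ and $u$. With $c_0$ and $C_1$ from section 2, define the decreasing function
\[
\mu(t)=\Big(\frac{c_0\,a}{2C_1V(t)}\Big)^{\frac1n},\qquad1\leq t\leq R .
\]
Take $q$ so large that proposition \ref{p2} applies and $4nq\mu(R)\geq\tau_0^{-2}$. Put $N=\dim\mathcal H_q$. For $\lambda\geq0$ let $\phi_\lambda=u-\lambda r^2$, and define an inner product on $\mathcal H_q$ by
\[
Q_\lambda(s,s')=\int_{B(p,2R)}\langle s,s'\rangle e^{q\phi_\lambda}.
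\]
It is positive definite by unique continuation. If $s_1,\dots,s_N$ is a $Q_\lambda$-orthonormal basis, set
\[
\beta_\lambda=\sum_{j=1}^N|s_j|^2e^{q\phi_\lambda}\quad\text{on }B(p,2R).
\]
Then $\int\beta_\lambda=N$. Since $L^q$ has rank one, $\beta_\lambda(x)$ is also the maximum of $|s(x)|^2e^{q\phi_\lambda(x)}$ over all $s\in\mathcal H_q$ with $Q_\lambda(s,s)=1$.

We first show that a small ball cannot hold most of the mass of $\beta_\lambda$. Let $1\leq t\leq R$ and $0\leq\lambda\leq\mu(t)$. Then $\Delta\phi_\lambda\geq\tr\sigma-4n\mu(t)$. Proposition \ref{p1} gives $\beta_\lambda\leq C_1q^n\mu(t)^n$ on $B(p,R)$. Hence
\[
\int_{B(p,t)}\beta_\lambda\leq C_1q^n\mu(t)^nV(t)=\frac12c_0\,a\,q^n\leq\frac N2 ,
\]
and so
\begin{equation}\label{mass}
\int_{t\leq r<2R}\beta_\lambda\geq\frac N2\qquad\text{for }1\leq t\leq R,\quad0\leq\lambda\leq\mu(t).
\end{equation}

Now compute the determinant of $Q_\lambda$ in a fixed basis of $\mathcal H_q$. Differentiating in $\lambda$, we find
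\[
-\frac{d}{d\lambda}\log\det Q_\lambda=q\int_{B(p,2R)}r^2\beta_\lambda=q\int_0^{2R}2t\Big(\int_{t\leq r<2R}\beta_\lambda\Big)dt .
\]
Integrate over $0\leq\lambda\leq\mu(1)$. The integrand is nonnegative, so we may keep only the pairs $(t,\lambda)$ covered by (\ref{mass}). This yields
\begin{equation}\label{low}
\log\det Q_0-\log\det Q_{\mu(1)}\geq qN\int_1^Rt\mu(t)\,dt .
\end{equation}

For the opposite bound, put $m=-\inf_{B(p,r_0)}u$. Since $u\leq0$, (\ref{sec}) gives for each $s\in\mathcal H_q$
\[
Q_0(s,s)\leq\int_M|s|^2\leq2\int_{B(p,r_0)}|s|^2\leq2e^{q(m+\mu(1)r_0^2)}Q_{\mu(1)}(s,s).
\]
Therefore
\begin{equation}\label{up}
\log\det Q_0-\log\det Q_{\mu(1)}\leq N\log2+qN\big(m+\mu(1)r_0^2\big).
\end{equation}
Combine (\ref{low}) and (\ref{up}), divide by $qN$ and let $q\to\infty$. We obtain
\[
\int_1^Rt\mu(t)\,dt\leq m+\mu(1)r_0^2 .
\]
This is (\ref{key}) with $D=\mu(1)r_0^2$.
\end{proof}

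We can now prove theorem \ref{thm2}. Apply proposition \ref{p4} to the function of proposition \ref{p3}. For $R\geq r_0$ we get
\[
\int_1^{12R}tk_\sigma(t)\,dt\geq c\,a^{\frac1n}\int_1^RtV(t)^{-\frac1n}dt-D .
\]
Since $V$ is increasing,
\[
\int_{12}^{12R}tV(t)^{-\frac1n}dt=144\int_1^RtV(12t)^{-\frac1n}dt\leq144\int_1^RtV(t)^{-\frac1n}dt .
\]
This proves (\ref{main1}) for $R\geq12r_0$. After enlarging $D$, it holds for all $R\geq1$.

To deduce (\ref{main2}), let $c$ be the constant in (\ref{main1}) and put
\[
w(t)=t^2V(t)^{-\frac1n},\qquad \psi(t)=tk_\sigma(t)-c\,a^{\frac1n}tV(t)^{-\frac1n}.
\]
By Bishop-Gromov, $1/w$ is positive and nonincreasing. By the second mean value theorem there is $\xi\in[1,R]$ with
\[
\int_1^R\Big(V(t)^{\frac1n}k_\sigma(t)-c\,a^{\frac1n}\Big)\frac{dt}t=\int_1^R\frac{\psi}{w}\,dt=\frac1{w(1)}\int_1^\xi\psi\,dt\geq-\frac{D}{w(1)} .
\]
The last step is (\ref{main1}) at the radius $\xi$. Theorem \ref{thm2} is proved.

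\section{\bf{Proof of theorem \ref{thm1} and the corollaries}}

Except in the proof of corollary \ref{cor3}, we take $L=K_M^{-1}$. Then $\sigma=Ric$ and $k_\sigma=k$. The function $w(t)$ above increases to $v^{-1/n}\in(0,\infty]$, so
\begin{equation}\label{ces}
\lim_{R\to\infty}\frac1{\log R}\int_1^RtV(t)^{-\frac1n}dt=v^{-\frac1n}.
\end{equation}

We also need theorem 1.1 of \cite{JL}. It states that on a complete K\"ahler manifold of complex dimension $n$ with $Ric\geq-(2n-1)$ and $\vol B(p,1)\geq v>0$, one has $\int_{B(p,1)}|Ric|\leq C(n,v)$. Applying it to the metrics $t^{-2}g$, we see that when $Ric\geq0$,
\begin{equation}\label{jl}
v>0\quad\Longrightarrow\quad\sup_{t>0}t^2k(t)<\infty .
\end{equation}

\begin{proof}[Proof of corollary \ref{cor1}]
We may assume $\int_MRic^n>0$. Let $0<a<\int_MRic^n$. Divide (\ref{main1}) by $\log R$ and use (\ref{ces}). We find $\gamma\geq c\,a^{1/n}v^{-1/n}$, which gives (\ref{bez1}). If $v>0$, then $\gamma<\infty$ by (\ref{jl}), so $\int_MRic^n$ is finite.

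Now let $n\geq2$. We use the inequality of Calabi and Yau,
\begin{equation}\label{cy}
V(s)\leq C\,\frac st\,V(t)\qquad\text{for }0<s\leq t.
\end{equation}
To see it for $s\leq t/2$, take $z$ with $d(z,p)=t$. Then $B(p,s)$ lies in the annulus $t-s\leq d(z,\cdot)\leq t+s$. By volume comparison, this annulus has volume at most $C\frac st\vol B(z,t+s)\leq C\frac stV(t)$.

Put $A_0=B(p,1)$, $A_j=B(p,2^j)\setminus B(p,2^{j-1})$ and $a_j=\|S\|_{L^n(A_j)}$. For $i\geq 1$ and $2^{i-1}\leq t\leq2^i$, H\"older's inequality and (\ref{cy}) give
\[
V(t)^{\frac1n}k(t)\leq C\sum_{j=0}^i\Big(\frac{V(2^j)}{V(2^i)}\Big)^{1-\frac1n}a_j\leq C\sum_{j=0}^i2^{-\frac{i-j}2}a_j .
\]
Suppose $2^J\leq R<2^{J+1}$. Sum over $1\leq i\leq J$ and use (\ref{main2}):
\[
c\,a^{\frac1n}J-D\leq\int_1^{2^J}V(t)^{\frac1n}k(t)\frac{dt}t\leq C\sum_{j=0}^Ja_j\leq C(J+1)^{1-\frac1n}\Big(\int_{B(p,R)}S^n\Big)^{\frac1n}.
\]
Dividing by $J$ and letting $R\to\infty$, we obtain (\ref{bez2}).
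\end{proof}

\begin{proof}[Proof of theorem \ref{thm1}]
Here $\int_MRic^n>0$, because the Ricci form is nonnegative everywhere and positive at a point.

Part I. If $t^2k(t)$ is bounded, then $\gamma<\infty$. If $\gamma<\infty$, then $v>0$ by (\ref{bez1}). If $v>0$, then $t^2k(t)$ is bounded by (\ref{jl}).

Part II. The case $\alpha=2$ is contained in part I. If $\alpha<2$, then (\ref{main1}) gives
\[
\frac{R^2-1}2\,V(R)^{-\frac1n}\leq\int_1^RtV(t)^{-\frac1n}dt\leq DR^{2-\alpha}.
\]
So $R^{-\alpha n}V(R)$ has a positive lower bound for $R\geq2$, and hence for $R\geq1$.

Part III. The hypothesis gives $\int_{A_j}S^n\leq D\,2^{-2nj}V(2^j)$ for $j\geq1$. If $v=0$, these numbers tend to zero. Then $\int_{B(p,R)}S^n=o(\log R)$, which contradicts (\ref{bez2}).
\end{proof}

Corollary \ref{cor2} follows at once from part III and theorem \ref{thmL}.

\begin{proof}[Proof of corollary \ref{cor3}]
Choose a point $x_0$ near which $F$ is biholomorphic. For $\Lambda>0$ put
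\[
\varphi=\log\big(1+\Lambda^2|F-F(x_0)|^2\big).
\]
Let $L$ be the trivial bundle with metric $e^{-\varphi}$, so that $\sigma=\ddb\varphi\geq0$. The measure $(\ddb\log(1+\Lambda^2|z|^2))^n$ on $\mathbb C^n$ has mass $(2\pi)^n$ and concentrates at the origin as $\Lambda\to\infty$. So we can fix $\Lambda$ with $\int_M\sigma^n>1$.

Apply proposition \ref{p4} with $a=1$ and $u=\varphi-\sup_{B(p,2R)}\varphi$. Since $\varphi\geq0$, for $R\geq r_0$ we get
\[
c\int_1^RtV(t)^{-\frac1n}dt-D\leq\sup_{B(p,2R)}\varphi\leq2\log\sup_{B(p,2R)}|F|+D .
\]
After enlarging $D$, this proves the first assertion for all $R\geq1$. The second follows from (\ref{ces}).
\end{proof}

\section{\bf{Examples}}

We check that the estimates have the right order, using the standard $U(n)$-invariant ansatz on $\mathbb C^n$. Fix $b\geq0$ and $A>b/n$. Put $y=\log|z|^2$, $\ell=\log(1+|z|^2)$ and
\[
\varphi=n\ell-b\log(A+\ell).
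\]
This is a convex function of $\ell$ with positive derivative, so $\ddb\varphi>0$. Regard $\varphi$ as a function of $y$, and define $x(y)>0$ by
\[
x(y)^n=n\int_{-\infty}^ye^{n\eta-\varphi(\eta)}\,d\eta .
\]
Then $x/|z|^2$ is a smooth positive function of $|z|^2\in[0,\infty)$. Hence $\omega=\ddb\int x\,dy$ is a K\"ahler metric on $\mathbb C^n$. Its determinant is $e^{-ny}x^{n-1}x'=e^{-\varphi}$, so $Ric=\ddb\varphi>0$.

As $y\to\infty$ we have $\varphi'\to n$, $x\asymp y^{(b+1)/n}$ and $x'\asymp x/y$. The distance to the origin is
\[
r\asymp\int\sqrt{x'}\,dy\asymp y^{\frac{b+1+n}{2n}},
\]
so the metric is complete. Geodesic balls about the origin are Euclidean balls. On such a ball, Stokes' theorem gives
\[
\int\omega^n=(2\pi x)^n,\qquad\int Ric\wedge\omega^{n-1}=(2\pi)^n\varphi'x^{n-1},\qquad\int Ric^n=(2\pi\varphi')^n .
\]
Thus $\int_{\mathbb C^n}Ric^n=(2\pi n)^n$, and for large $t$,
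\[
k(t)\asymp V(t)^{-\frac1n}\asymp t^{-\alpha},\qquad\alpha=\frac{2(b+1)}{b+1+n}.
\]
As $b$ varies, $\alpha$ takes every value in $[\frac2{n+1},2)$. For these metrics the two sides of (\ref{main1}) have the same order, and so do the two sides of (\ref{main2}). The exponent in part II of theorem \ref{thm1} is attained; for $\alpha=2$ it is optimal by Bishop's theorem. Finally $\log|z|\asymp r^{2-\alpha}$, so the identity map shows that corollary \ref{cor3} also has the optimal order.

\end{document}
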